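\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\C}{{\mathbf C}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Qb}{{\overline{\mathbf Q}}}
\newcommand{\fam}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\oo}{{\mathcal O}}
\newcommand{\gal}{\operatorname{Gal}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\vsp}{\vspace{8pt}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Counting decompositions of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational function of degree $n$ over a field of characteristic
zero. Combining the Riemann-Hurwitz formula with an isoperimetric inequality
in the monodromy group, we show that $f$ is a composite of two rational
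functions in only $O(n\log\log n)$ inequivalent ways, and we find the exact
maximum for all large even $n$. As a consequence, all complete decompositions
of a rational function over a number field can be listed in polynomial time.
Over $\Q$, the number of decompositions with prescribed degrees is bounded by
an absolute constant. The same constant bounds the number of inequivalent
rational functions of equal degree which can have infinitely many common
values on $\Q$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $K$ be a field of characteristic zero, and let $f\in K(x)$ have degree
$n\ge 1$. A \emph{decomposition} of $f$ of \emph{type} $(d,m)$ is an identity
$f=\phi\circ\psi$, where $\phi,\psi\in K(x)$ have degrees $d$ and $m$. We do
not distinguish it from $(\phi\circ\nu^{-1})\circ(\nu\circ\psi)$ when
$\nu\in K(x)$ has degree one. By L\"uroth's theorem, the decompositions of $f$
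then correspond, through $\psi\mapsto K(\psi)$, to the fields between $K(f)$
and $K(x)$. The maximal chains of such fields are the \emph{complete}
decompositions of $f$, that is, its expressions as a composite of
indecomposable functions. How many decompositions can $f$ have?

For polynomials the answer goes back to Ritt \cite{ritt}, Engstrom
\cite{engstrom} and Levi \cite{levi}: there is at most one of each type. See
\cite{zm} for a modern account, and \cite{laurent1}, \cite{laurent2} for the
decompositions of Laurent polynomials. These results depend on $f$ having at
most two poles, and uniqueness fails already for $x^2+x^{-2}$
(cf.~\cite{gs}). For general $f$, Galois theory bounds the number of
decompositions in terms of $n$ \cite[\S 2]{kz}. In fact there are at most
$n^{\log_2 n}$, because a subgroup of the monodromy group which contains a
point stabilizer is generated by that stabilizer and at most $\log_2 n$ of its
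cosets. In characteristic $p$ this is close to the truth
(cf.~\cite{giesbrecht}), since $x^q-x$ has one decomposition over $\F_q$ for
each $\F_p$-subspace of $\F_q$.

The question also arises in computer algebra. Zippel \cite{zippel} showed how
to find one decomposition in polynomial time, while the algorithms of
Alonso-Gutierrez-Recio \cite{agr} and Ayad-Fleischmann \cite{af} for finding
all of them take exponential time. More recently, Allem, Capaverde, van Hoeij
and Szutkoski \cite{achs} computed the lattice of intermediate fields at a
cost which is polynomial except for one factor, the number of these fields. As
far as we know, it has remained open whether that number is polynomially
bounded in characteristic zero.

\vsp

In this paper we show that it is, and we determine its maximal size. Write
$N(f;d,m)$ for the number of decompositions of type $(d,m)$, and $N(f)$ for
the total number, trivial ones included. Let $\tau(\ell)$ and $\sigma(\ell)$
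be the number and the sum of the divisors of $\ell$. With $\ell=\gcd(d,m)$, put
$$
M(d,m)=
\begin{cases}
\sigma(\ell) & \text{if $m$ is odd,}\\
\max\{d,\sigma(\ell)\} & \text{if $m$ is even.}
\end{cases}
$$
The symbols $c_0,c_1,c_2,c_3,n_0$ denote absolute constants.

\begin{thm}
\label{thm:type}
Let $d,m$ be positive integers, and let $\ell=\gcd(d,m)$.

{\rm (a)} Every $f\in K(x)$ of degree $dm$ satisfies
$$
N(f;d,m)\le M(d,m)+4\tau(\ell)+c_1 .
$$

{\rm (b)} Some $f\in\C(x)$ of degree $dm$ satisfies $N(f;d,m)\ge M(d,m)$.
\end{thm}

\begin{thm}
\label{thm:total}
Let $f\in K(x)$ have degree $n$.

{\rm (a)} If $n\ge n_0$ is even, then
$$
N(f)\le \sigma(n/2)+\tau(n/2).
$$
For $K=\C$, equality holds if and only if
$f=\nu_1\circ(x^{n/2}+x^{-n/2})\circ\nu_2$ with $\nu_1,\nu_2$ of degree one.

{\rm (b)} If $n$ is odd, then $N(f)=O_\epsilon(n^{1/2+\epsilon})$ for every
$\epsilon>0$.

{\rm (c)} The function $f$ has at most $n^{c_2}$ complete decompositions. If
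$K$ is a fixed number field, a deterministic algorithm lists all of them in
time polynomial in $n$ and in the bit size of the coefficients of $f$.
\end{thm}

\begin{remark}
In particular $N(f)=O(n\log\log n)$ as $n\to\infty$, and this order is
attained. The exponent $1/2$ in Part (b) is also optimal, by Theorem
\ref{thm:type}(b) with $d=m$ odd. On the other hand, the constants produced by
our proof, although effective, are enormous (Remark \ref{rem:size}). We do not
determine the maximum of $N(f)$ in small degree.
\end{remark}

\vsp

The examples behind Theorem \ref{thm:type}(b) need many roots of unity or many
isogenies, and these are not available over $\Q$. There the uniqueness theorem
for polynomials extends to all rational functions, up to a bounded factor.

\begin{thm}
\label{thm:Q}
{\rm (a)} Every $f\in\Q(x)$ has at most $c_3$ decompositions over $\Q$ of each
type.

{\rm (b)} Let $\phi_1,\ldots,\phi_s\in\Q(x)$ have the same positive degree,
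and suppose that $\phi_j\ne\phi_i\circ\nu$ whenever $i\ne j$ and
$\nu\in\Q(x)$ has degree one. If $s>c_3$, then
$\phi_1(\Q)\cap\cdots\cap\phi_s(\Q)$ is finite.
\end{thm}

\vsp

All three theorems come from one geometric statement. Call a cover of curves
\emph{non-hyperbolic} if its Galois closure has genus at most $1$. Power maps,
Chebyshev polynomials and Latt\`es maps are examples.

\begin{thm}
\label{thm:structure}
Let $X\to Y$ be a cover of curves over $\C$ or $\Qb$, with $X$ of genus at
most $1$. Let $m\ge1$, and let $\mathcal W$ be a set of intermediate curves
$W$ with $m/2\le\deg(X\to W)\le m$. Then there is a factorization
$$
X\to X'\to Y'\to Y
$$
such that $X'\to Y'$ is non-hyperbolic, and all but at most $c_0$ members of
$\mathcal W$ lie between $X'$ and $Y'$.
\end{thm}

Non-hyperbolic covers are known to be the exceptions in related problems. The
closest result is due to Pakovich \cite{pakovich}: a \emph{fixed} rational
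function $\phi$ is non-hyperbolic if the curve $\phi(x)=\phi_1(y)$ is
irreducible of genus zero for functions $\phi_1$ of arbitrarily large degree.
The idea that a fiber product of small genus forces almost all points of each
fiber to have the same ramification index appears in the work of Neftin and
Zieve \cite{nz} on indecomposable covers, who attribute it to Do and Zieve. We
reach a conclusion of this kind for arbitrary covers by means of an
isoperimetric inequality. The classification of finite simple groups is not
used.

\vsp

In section \ref{sec:ram} we encode the ramification of $X\to Y$ by subsets of
the monodromy group, and we show that these subsets are almost invariant under
the subgroup attached to any intermediate curve. In section \ref{sec:unions}
we prove that many such subgroups have a large union, and that a set which is
almost invariant under a large generating set is almost empty or almost
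everything. Section \ref{sec:structure} deduces Theorem \ref{thm:structure}.
In section \ref{sec:count} we count the intermediate curves of a
non-hyperbolic cover, which gives Theorems \ref{thm:type} and
\ref{thm:total}. In section \ref{sec:Q} we repeat the count over $\Q$ and
prove Theorem \ref{thm:Q}.

\vsp

\section{Ramification in intermediate curves}
\label{sec:ram}

In sections \ref{sec:ram}--\ref{sec:structure} the ground field is $\C$ or
$\Qb$. Curves are smooth, projective and connected, a cover is a non-constant
morphism, and $g(X)$ is the genus of $X$. Fix a cover $X\to Y$ with
$$
g(X)\le 1 .
$$
An \emph{intermediate curve} is a field between the function fields of $Y$ and
$X$, viewed as a curve. Choose a Galois cover $Z\to Y$ which factors through
$X$, let $G$ be its group, and write $X=Z/J$. The intermediate curves are then
the quotients $Z/H$ with $J\subset H\subset G$, and all of them have genus at
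most $1$.

For each $y\in Y$ choose a point $z_y\in Z$ above $y$, and a generator
$\gamma_y$ of its stabilizer in $G$. Thus $\gamma_y=1$ for all but finitely
many $y$.

\begin{defn}
Let $H$ be any subgroup of $G$, and let $y\in Y$.
\begin{itemize}
\item[(a)] For $a\in G$, let $e_H(y,a)$ be the least $t\ge1$ such that
$a\gamma_y^ta^{-1}\in H$.
\item[(b)] For $t\ge1$, let
$$
F_H(y,t)=\{a\in G: a\gamma_y^ta^{-1}\in H\}=\{a\in G: e_H(y,a)\mid t\}.
$$
\item[(c)] Let
$$
\rho(H)=\frac1{|G|}\sum_{y\in Y}\sum_{a\in G}\Bigl(1-\frac1{e_H(y,a)}\Bigr).
$$
\end{itemize}
\end{defn}

The next lemma is the Riemann-Hurwitz formula written in terms of double
cosets. For this description of the fibers, see Hajir and Wong
\cite[\S 4]{hw}, who use the sets $F_H(y,1)$ to bound the genus of $Z/H$ from
below.

\begin{lem}
\label{lem:rh}
For every subgroup $H$ of $G$,
$$
\rho(H)=2-2g(Y)+\frac{2g(Z/H)-2}{[G:H]} .
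$$
\end{lem}

\begin{proof}
The points of $Z/H$ above $y$ correspond to the double cosets
$Ha\langle\gamma_y\rangle$, the double coset of $a$ giving the image of
$az_y$. The stabilizer of $az_y$ is generated by $a\gamma_ya^{-1}$, so this
image has ramification index $e_H(y,a)$ over $Y$. The double coset has
$|H|\,e_H(y,a)$ elements. Hence the part above $y$ of the ramification divisor
of $Z/H\to Y$ has degree
$$
\frac1{|H|}\sum_{a\in G}\Bigl(1-\frac1{e_H(y,a)}\Bigr).
$$
Sum over $y$ and apply Riemann-Hurwitz.
\end{proof}

For $A\subset G$ and $u\in G$, put $\partial_u(A)=|uA\setminus A|$. Since
$|uA|=|A|$, we have
\begin{equation}
\label{eq:partial}
\partial_u(G\setminus A)=\partial_u(A),
\qquad
\partial_{uv}(A)\le\partial_u(A)+\partial_v(A).
\end{equation}
The sets $F_J(y,t)$ depend only on $X\to Y$. The following lemma says that
every intermediate curve supplies a group of approximate symmetries for them.

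\begin{lem}
\label{lem:invariant}
Suppose $J\subset H\subset G$. For each $y\in Y$ let $t_y$ be an integer with
$1\le t_y\le6$. Then for every $u\in H$,
$$
\sum_{y\in Y}\partial_u\bigl(F_J(y,t_y)\bigr)\le 24\,|H| .
$$
\end{lem}

\begin{proof}
As $g(Z/J)\le1$ and $g(Z/H)\ge0$, Lemma \ref{lem:rh} gives
$\rho(J)-\rho(H)\le 2/[G:H]$. In other words,
\begin{equation}
\label{eq:budget}
\sum_{y\in Y}\sum_{a\in G}
\Bigl(\frac1{e_H(y,a)}-\frac1{e_J(y,a)}\Bigr)\le 2|H| .
\end{equation}
Every term is non-negative, because $e_H(y,a)$ divides $e_J(y,a)$. Suppose $a$
lies in $F_H(y,t_y)$ but not in $F_J(y,t_y)$. Then $e_H(y,a)$ is at most $6$
and is a proper divisor of $e_J(y,a)$, so the term indexed by $(y,a)$ is at
least $1/12$. By (\ref{eq:budget}),
$$
\sum_{y\in Y}\bigl|F_H(y,t_y)\setminus F_J(y,t_y)\bigr|\le 24\,|H| .
$$
Finally, $F_H(y,t)$ contains $F_J(y,t)$ and is stable under left
multiplication by $H$, so it contains $uF_J(y,t)$.
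\end{proof}

\vsp

\section{Unions of subgroups}
\label{sec:unions}

We keep the notation of section \ref{sec:ram}. A family of subgroups
containing $J$ will be treated in one of two ways, according to the size of
its union.

\subsection{Small unions}
\mbox{ }

In an arbitrary finite group, many subgroups of the same order can have a
small union; the hyperplanes of $\F_2^r$ are an example. The hypothesis
$g(X)\le1$ rules this out.

\begin{lem}
\label{lem:index}
Suppose $J\subset H\subset G$, and let $D$ be a positive integer. Then at most
$(D!)^{2D+2}$ subgroups of index $\le D$ in $H$ contain $J$.
\end{lem}

\begin{proof}
Put $W=Z/H$ and $m=[H:J]$. The ramification divisor of $X\to W$ has degree at
most $2m$. Let $Q$ be one of the subgroups in question, and let $w\in W$ be a
branch point of $Z/Q\to W$. The ramification divisor of $X\to W$ contains the
pull-back of that of $Z/Q\to W$, so its part above $w$ has degree at least
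$[Q:J]\ge m/D$. Thus there is a single set $S\subset W$ with $|S|\le2D$
outside which all the covers $Z/Q\to W$ are unramified.

The groups $Q$ therefore give distinct open subgroups of index $\le D$ in the
\'etale fundamental group of $W\setminus S$. Since $g(W)\le1$, this group is
topologically generated by $2D+2$ elements. Each open subgroup of index
$\le D$ is the stabilizer of the letter $1$ under a continuous homomorphism to
$S_D$, and there are at most $(D!)^{2D+2}$ such homomorphisms.
\end{proof}

For a positive integer $L$, set
$$
B(L)=D\,(D!)^{2D+2}(DL)^D, \qquad\text{where } D=8L .
$$

\begin{prop}
\label{prop:small}
Let $h>0$, and let $\fam$ be a set of subgroups $H$ of $G$ with $J\subset H$
and $h/2\le|H|\le h$. If the union of these subgroups has at most $Lh$
elements, then $|\fam|\le B(L)$.
\end{prop}

\begin{proof}
Let $U$ be the union, put $s=|\fam|$, and assume $s>0$. Let $r(a)$ be the
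number of members of $\fam$ which contain $a$. By the Cauchy-Schwarz
inequality,
$$
\sum_{H,H'\in\fam}|H\cap H'|=\sum_{a\in U}r(a)^2
\ge\frac{(sh/2)^2}{Lh}=\frac{2s^2h}{D}.
$$
So some $H_1\in\fam$ satisfies $\sum_{H\in\fam}|H\cap H_1|\ge 2sh/D$. The terms
smaller than $h/D$ contribute at most $sh/D$ to this sum, and no term exceeds
$h$. Hence $|H\cap H_1|\ge h/D$ for at least $s/D$ members $H$ of $\fam$.

For such a member, $Q=H\cap H_1$ contains $J$ and has index at most $D$ in
both $H_1$ and $H$. Lemma \ref{lem:index} leaves at most $(D!)^{2D+2}$
possibilities for $Q$. Once $Q$ is fixed, $U$ contains at most $DL$ left
cosets of $Q$, and $H$ is a union of at most $D$ of them. This leaves at most
$(DL)^D$ possibilities for $H$, whence $s/D\le (D!)^{2D+2}(DL)^D$.
\end{proof}

\subsection{Large unions}
\mbox{ }

When the union is large we will use it as a generating set in the following
isoperimetric inequality. The argument is a known one; see Olson \cite{olson}
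and Coulhon and Saloff-Coste \cite{csc}. We include it in order to have the
constants.

\begin{lem}
\label{lem:iso}
Let $A$ be a subset of a finite group $G$.

{\rm (a)} If $S\subset G$ is non-empty and $|S|\ge2|A|$, then
$$
\frac1{|S|}\sum_{u\in S}\partial_u(A)\ge\frac{|A|}2 .
$$

{\rm (b)} Let $U$ be a generating set of $G$ with $1\in U=U^{-1}$. Suppose
that $|A|\le|G|/2$, that $\partial_u(A)\le\lambda$ for all $u\in U$, and that
$|U|\ge16\lambda$. Then $|A|\le2\lambda$.
\end{lem}

\begin{proof}
We have $\sum_{u\in G}|uA\cap A|=|A|^2$. So the average of $|uA\cap A|$ over
$S$ is at most $|A|^2/|S|\le|A|/2$, which is (a).

For (b) we may assume that $A$ is non-empty. Let $j\ge0$ be the integer with
$$
j|U|<2|A|\le(j+1)|U|,
$$
and let $S=U^{3j+1}$. We claim that $|S|\ge2|A|$. This is clear if $S=G$. If
not, then $G$ has elements $a_0,a_1,\ldots,a_j$ of word lengths
$0,3,\ldots,3j$ with respect to $U$. The sets $Ua_i$ are disjoint and lie in
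$S$, so $|S|\ge(j+1)|U|$, and the claim follows.

By (\ref{eq:partial}), $\partial_u(A)\le(3j+1)\lambda$ for all $u\in S$. Part
(a) now gives $|A|\le2(3j+1)\lambda$. If $j\ge1$, this implies
$|A|\le8j\lambda\le j|U|/2$, contrary to the choice of $j$. So $j=0$ and
$|A|\le2\lambda$.
\end{proof}

\vsp

\section{Large families of intermediate curves}
\label{sec:structure}

We now put together the results of the last two sections. We also need the
elementary fact behind Hurwitz's bound $84(g-1)$: for positive integers
$t_1,\ldots,t_r$,
\begin{equation}
\label{eq:hurwitz}
\sum_{i}\Bigl(1-\frac1{t_i}\Bigr)<2+\frac1{42}
\quad\Longrightarrow\quad
\sum_{i}\Bigl(1-\frac1{t_i}\Bigr)\le2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Take $c_0=B(25000)$. If $|\mathcal W|\le c_0$ we can choose $X'=Y'=Y$, so
suppose $|\mathcal W|>c_0$. Let $\fam$ be the set of subgroups corresponding
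to $\mathcal W$, and let $U$ be their union. Put $h=m|J|$, so that
$h/2\le|H|\le h$ for all $H\in\fam$. By Proposition \ref{prop:small},
\begin{equation}
\label{eq:big}
|U|>25000\,h .
\end{equation}
Let $Y'$ be the quotient of $Z$ by the group generated by $U$. After replacing
$Y$ by $Y'$, we may assume that $U$ generates $G$. If $g(Y)=1$, then $X\to Y$
is a cover of curves of genus one. Such a cover is Galois, and we can take
$X'=X$. So assume $g(Y)=0$. Then $\rho(J)\le2$ by Lemma \ref{lem:rh}.

\vsp

\framebox{\sc Step I.}
We attach a typical ramification index to each fiber of $X\to Y$.

Let $y\in Y$ and $1\le t\le6$. Lemma \ref{lem:invariant} shows that
$\partial_u(F_J(y,t))\le24h$ for all $u\in U$, and by (\ref{eq:partial}) the
same holds for the complement of $F_J(y,t)$. In view of (\ref{eq:big}), Lemma
\ref{lem:iso}(b) applies with $\lambda=24h$ to the smaller of these two sets.
Therefore
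\begin{equation}
\label{eq:dichotomy}
|F_J(y,t)|\le48h
\qquad\text{or}\qquad
|G\setminus F_J(y,t)|\le48h .
\end{equation}
Let $t_y$ be the least $t\le6$ for which the second inequality holds, and put
$t_y=7$ if there is none. Note that $t_y=1$ whenever $\gamma_y=1$.

If $e_J(y,a)<t_y$, then $a\in F_J(y,t)$ for some $t<t_y$. By
(\ref{eq:dichotomy}), for each $y$ this happens for at most $6\cdot48h=288h$
elements $a$. Using (\ref{eq:big}) we get
$$
2\ge\rho(J)\ge\Bigl(1-\frac{288}{25000}\Bigr)
\sum_{y\in Y}\Bigl(1-\frac1{t_y}\Bigr).
$$
Since $288/25000<1/85$, the sum on the right is less than
$2\cdot\frac{85}{84}=2+\frac1{42}$. By (\ref{eq:hurwitz}),
\begin{equation}
\label{eq:signature}
\sum_{y\in Y}\Bigl(1-\frac1{t_y}\Bigr)\le2 .
\end{equation}

\vsp

\framebox{\sc Step II.}
We construct $X'$.

Let $V=\{y\in Y: t_y\le6\}$, and let $R$ be the normal subgroup of $G$
generated by the conjugates of the elements $\gamma_y^{t_y}$ with $y\in V$.
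Then $e_R(y,a)$ divides $t_y$ for all $y\in V$ and $a\in G$. So a point of $V$
contributes at most $1-1/t_y$ to $\rho(R)$, and any other point contributes
less than $1$.

If $V=Y$, then $\rho(R)\le2$ by (\ref{eq:signature}). If some $t_y$ equals
$7$, then (\ref{eq:signature}) shows that the list of those $t_y$ which exceed
$1$ either has at most two entries or is $(2,2,7)$. In both cases
$\rho(R)\le2$ again. Lemma \ref{lem:rh} now gives $g(Z/R)\le1$. Put $X'=Z/JR$.
The Galois cover $Z/R\to Y$ factors through $X'$, so $X'\to Y$ is
non-hyperbolic.

\vsp

\framebox{\sc Step III.}
We count the exceptions.

Call $H\in\fam$ exceptional if it does not contain $R$. Every other member of
$\fam$ contains $JR$, and so gives a curve between $X'$ and $Y$. For $y\in V$
put $A_y=G\setminus F_J(y,t_y)$. Then $|A_y|\le48h\le|U|/2$. By Lemma
\ref{lem:iso}(a), (\ref{eq:partial}) and Lemma \ref{lem:invariant},
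\begin{equation}
\label{eq:total}
\sum_{y\in V}|A_y|
\le\frac2{|U|}\sum_{u\in U}\sum_{y\in V}\partial_u(A_y)\le48h .
\end{equation}

Let $H$ be exceptional. By the definition of $R$, there is a point $y\in V$
with $F_H(y,t_y)\ne G$. The complement of $F_H(y,t_y)$ is a union of cosets
$Ha$, and it lies in $A_y$. Hence there are at least $|H|\ge h/2$ pairs
$(y,a)$ with $y\in V$ and $Ha\subset A_y$. Each such pair has $a\in A_y$, so by
(\ref{eq:total}) at most $48h$ pairs are available in all.

Consequently, if there are $b>0$ exceptional subgroups, then some pair $(y,a)$
serves at least $b/96$ of them. These subgroups all lie in $A_ya^{-1}$, a set
of at most $48h$ elements. Proposition \ref{prop:small} gives
$b\le96\,B(48)\le c_0$.
\end{proof}

\begin{remark}
\label{rem:size}
The proof gives $c_0<\exp(10^{12})$. Nearly all of this comes from the crude
count in Lemma \ref{lem:index}, and we expect the true value to be small.
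\end{remark}

\begin{remark}
Suppose that every non-hyperbolic cover $X'\to Y'$ between two intermediate
curves of $f\in\C(x)$ has degree at most $D$. Such a cover has at most $2^D$
intermediate curves. Applying Theorem \ref{thm:structure} with
$m=n,n/2,n/4,\ldots$, we get $N(f)\le(c_0+2^D)(1+\log_2n)$.
\end{remark}

\vsp

\section{Non-hyperbolic covers}
\label{sec:count}

In this section we work over $\C$. In subsection \ref{subsec:groups} we count
the intermediate curves of a non-hyperbolic rational function. The proofs of
Theorems \ref{thm:type} and \ref{thm:total} follow in subsections
\ref{subsec:type} and \ref{subsec:total}.

\subsection{Groups acting in genus zero and one}
\label{subsec:groups}
\mbox{ }

\begin{lem}
\label{lem:abelian}
An abelian group of order $dm$ which can be generated by two elements has at
most $\sigma(\gcd(d,m))$ subgroups of order $m$. Equality holds for
$\Z/d\times\Z/m$.
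\end{lem}

\begin{proof}
We may assume that $d$ and $m$ are powers of one prime. By duality, a finite
abelian group has as many subgroups of order $m$ as of index $m$. So we may
also assume that $d\le m$, and then $\gcd(d,m)=d$. Our group is a quotient of
$\Z^2$, which has exactly $\sigma(d)$ subgroups of index $d$. This gives the
bound. All of these subgroups contain $d\Z^2$, hence also $d\Z\times m\Z$, and
this gives the case of equality.
\end{proof}

Let $E$ be a curve of genus one. We identify its Jacobian $E_0$ with the group
of translations of $E$. The quotient $\mu=\aut(E)/E_0$ is the automorphism
group of the elliptic curve $E_0$, and it is cyclic of order $2$, $4$ or $6$.
For a finite subgroup $H$ of $\aut(E)$, write $T_H=H\cap E_0$, and let $\mu_H$
be the image of $H$ in $\mu$. Note that $T_H$ is stable under $\mu_H$.

\begin{prop}
\label{prop:count}
Let $E$ be a curve of genus at most $1$, and let $\Delta\subset\Gamma$ be
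finite subgroups of $\aut(E)$ with $g(E/\Delta)=0$. Let $s$ be the number of
groups $H$ such that
$$
\Delta\subset H\subset\Gamma,\qquad [\Gamma:H]=d,\qquad [H:\Delta]=m,
$$
and put $\ell=\gcd(d,m)$.

{\rm (a)} If $g(E)=0$, then either $s\le59$, or $m$ is even and $s\le d+1$.

{\rm (b)} If $g(E)=1$, then $s\le\sigma(\ell)+4\tau(\ell)$.
\end{prop}

\begin{proof}
(a) The group $\Gamma$ is cyclic, dihedral, or one of $A_4,S_4,A_5$. The last
three have at most $59$ subgroups each, and $s\le1$ in the cyclic case. Let
$\Gamma$ be dihedral, with cyclic subgroup $T$ of index $2$. At most one $H$
lies in $T$. For any other $H$, the intersection $T'=H\cap T$ is the subgroup
of index $d$ in $T$, and $H\setminus T'$ is one of the $d$ cosets of $T'$ in
$\Gamma\setminus T$. So $s\le d+1$. If $\Delta\not\subset T$, then this coset
is determined by $\Delta$, and $s\le1$. If $\Delta\subset T$ and some $H$ is
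not contained in $T$, then $m=2[T':\Delta]$ is even.

\vsp

(b) Since $E/\Delta$ has genus zero, $\mu_\Delta$ is non-trivial. So
$[\mu_\Gamma:\mu_\Delta]\le3$, and $\mu_H$ is either $\mu_\Delta$ or
$\mu_\Gamma$. The choice of $\mu_H$ fixes the two indices
\begin{equation}
\label{eq:indices}
[T_H:T_\Delta]=\frac m{[\mu_H:\mu_\Delta]},
\qquad
[T_\Gamma:T_H]=\frac d{[\mu_\Gamma:\mu_H]} .
\end{equation}

\vsp

\noindent
\framebox{{\bf Case:} $\mu_H=\mu_\Delta$}

Here $H=T_H\Delta$ is determined by the subgroup $T_H/T_\Delta$ of
$T_\Gamma/T_\Delta$, which is an abelian group on two generators. By
(\ref{eq:indices}) and Lemma \ref{lem:abelian}, there are at most
$\sigma(\ell)$ such $H$.

\vsp

\noindent
\framebox{{\bf Case:} $\mu_H=\mu_\Gamma\ne\mu_\Delta$}

Now $\mu_H=\mu$ has order $4$ or $6$, and $E_0\simeq\C/\oo$, where
$\oo=\Z[\mu]$ is the ring of Gaussian or Eisenstein integers. Both $T_H$ and
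$T_\Gamma$ are $\oo$-modules. Every finite submodule of $\C/\oo$ is cyclic, so
$T_\Gamma/\oo T_\Delta\simeq\oo/\mathfrak n$ for some ideal $\mathfrak n$. The
submodule $T_H/\oo T_\Delta$ corresponds to $\mathfrak b/\mathfrak n$ for a
factorization $\mathfrak n=\mathfrak a\mathfrak b$. By (\ref{eq:indices}), the
norm of $\mathfrak b$ is $d$, and the norm of $\mathfrak a$ is a fixed divisor
of $m$.

For a prime $p$, at most $v+1$ ideals of $\oo$ have norm $p^v$. Also, the part
above $p$ of either factor $\mathfrak a,\mathfrak b$ determines that of the
other. So there are at most $v_p(\ell)+1$ choices above $p$, and at most
$\tau(\ell)$ choices for $T_H$.

Fix $T=T_H$. It is normal in $\Gamma$, and $H/T$ maps isomorphically onto
$\mu$. Fix also a generator $\zeta$ of $\mu$, and an element $\delta\in\Delta$
whose image $\eta\in\mu$ is non-trivial. Then $H/T$ is generated by an element
of $\Gamma/T$ which lies above $\zeta$ and commutes with $\delta T$. Two such
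elements differ by a point of the elliptic curve $E_0/T$ fixed by $\eta$. The
number of these points is $|1-\eta|^2\le4$. Hence this case contributes at
most $4\tau(\ell)$ groups.
\end{proof}

\subsection{Proof of Theorem \ref{thm:type}}
\label{subsec:type}
\mbox{ }

Distinct decompositions over $K$ stay distinct over any extension $K'$ of $K$,
because $K'(\psi)\cap K(x)=K(\psi)$. The decompositions of $f$ involve only
finitely many coefficients, and the field generated by these embeds in $\C$.
So it is enough to prove upper bounds for $K=\C$.

Apply Theorem \ref{thm:structure} to $f:\mathbf P^1\to\mathbf P^1$ and the
intermediate curves of type $(d,m)$. Let $E$ be the Galois closure of
$X'\to Y'$, and write $X'=E/\Delta$ and $Y'=E/\Gamma$. Then $g(X')=0$. With at
most $c_0$ exceptions, our curves have the form $E/H$ with
$\Delta\subset H\subset\Gamma$, where $[\Gamma:H]$ is a fixed divisor $d'$ of
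$d$ and $[H:\Delta]$ is a fixed divisor $m'$ of $m$. Now $\gcd(d',m')$ divides
$\ell$, and $m'$ can be even only if $m$ is. Proposition \ref{prop:count}
therefore gives Part (a), with $c_1=c_0+59$.

\vsp

For Part (b), take an elliptic curve $E$ and a subgroup
$P\simeq\Z/d\times\Z/m$ of $E$. The cover
$$
E/\{\pm1\}\to E/(P\rtimes\{\pm1\})
$$
is a rational function of degree $dm$. Each subgroup $T\subset P$ of order $m$
gives an intermediate curve $E/(T\rtimes\{\pm1\})$ of type $(d,m)$, and by
Lemma \ref{lem:abelian} there are $\sigma(\ell)$ of these.

If $m$ is even, consider also $f=x^{dm/2}+x^{-dm/2}$. For each $d$-th root of
unity $\zeta$, this is the sum of the $d$-th powers of $x^{m/2}$ and
$\zeta x^{-m/2}$, whose product is constant. So $f$ is a polynomial in
$\psi_\zeta=x^{m/2}+\zeta x^{-m/2}$. A field which contains $\C$ and two of the
$\psi_\zeta$ contains $x^{m/2}$. Hence the $d$ fields $\C(\psi_\zeta)$, each of
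index $m$ in $\C(x)$, are distinct. \qed

\subsection{Proof of Theorem \ref{thm:total}}
\label{subsec:total}
\mbox{ }

\framebox{\sc Step I.}
We prove (a) and (b), again with $K=\C$. If $dm=n$, then
$\ell=\gcd(d,m)\le\sqrt n$, so
$$
\sum_{dm=n}\bigl(\sigma(\ell)+4\tau(\ell)+c_1\bigr)
=O_\epsilon(n^{1/2+\epsilon}).
$$
Together with Theorem \ref{thm:type}(a) this proves (b). Now let $n$ be even.
Then $m$ is even exactly when $d$ divides $n/2$. Using Theorem
\ref{thm:type}(a) for every type other than $(n/2,2)$, we find
\begin{equation}
\label{eq:even}
N(f)\le N(f;n/2,2)+\sigma(n/2)-\frac n2+O_\epsilon(n^{1/2+\epsilon}).
\end{equation}
Quadratic extensions are Galois, so $N(f;n/2,2)$ is the number of involutions
in the group
$$
\Gamma_f=\{\nu\in PGL_2(\C): f\circ\nu=f\},
$$
whose order divides $n$. Suppose $|\Gamma_f|\le n/2$. The list of finite
subgroups of $PGL_2(\C)$ shows that $\Gamma_f$ has at most $\max\{15,n/4+1\}$
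involutions. Then (\ref{eq:even}) gives $N(f)<\sigma(n/2)$ for large $n$.

Otherwise $\C(x)/\C(f)$ is Galois with group $\Gamma_f$, which for $n>60$ is
cyclic or dihedral. The cyclic group has $\tau(n)$ subgroups, and this is less
than $\sigma(n/2)$ for large $n$. The dihedral group has exactly
$\sigma(n/2)+\tau(n/2)$ subgroups. It is conjugate in $PGL_2(\C)$ to the group
of all maps $x\mapsto\zeta x^{\pm1}$ with $\zeta^{n/2}=1$, whose fixed field is
$\C(x^{n/2}+x^{-n/2})$. This proves (a).

\vsp

\framebox{\sc Step II.}
Next we count complete decompositions. By Theorem \ref{thm:type}(a), there is
an absolute constant $\kappa$ such that $N(f;d,m)\le d^\kappa$ whenever
$d\ge2$. Let $C(n)$ be the largest number of complete decompositions of a
function of degree $n$ over $K$, with $C(1)=1$. A maximal chain starting at
$K(f)$ consists of a first step $K(f)\subset K(\psi)$, followed by a maximal
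chain starting at $K(\psi)$. So
$$
C(n)\le\sum_{d\mid n,\ d\ge2}d^\kappa\,C(n/d)\qquad(n\ge2).
$$
Since $\sum_{d\ge2}d^{-2}<1$, induction gives $C(n)\le n^{\kappa+2}$.

\vsp

\framebox{\sc Step III.}
It remains to give the algorithm. Any method whose cost is polynomial in the
size of the input and the output will now do; compare \cite{achs}. Here is a
simple one, based like those of \cite{agr} and \cite{achs} on one bivariate
factorization.

Write $f=p/q$ in lowest terms, and factor $p(x)q(y)-p(y)q(x)$ into irreducible
polynomials $\Phi_1,\ldots,\Phi_r\in K[x,y]$. We have $r\le n$, and the
factorization takes polynomial time \cite{lenstra}. Let $\Omega$ be the set of
conjugates of $x$ over $K(f)$. The Galois orbits on $\Omega\times\Omega$ are
the zero sets $O_j$ of the $\Phi_j$. The intermediate fields correspond to
those unions of orbits which are equivalence relations on $\Omega$.

The orbit $O_k$ lies in the composite of the relation $O_i$ with the transpose
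of $O_j$ if and only if $\Phi_k$ divides
$\operatorname{Res}_z(\Phi_i(x,z),\Phi_j(y,z))$. After these $r^3$
divisibility tests, we can compute in polynomial time the equivalence relation
generated by any set of orbits. Starting from equality and adjoining one orbit
at a time, we reach all invariant equivalence relations with at most $rN(f)$
such computations.

For the relation $\bigcup_{j\in I}O_j$, the product $\prod_{j\in I}\Phi_j$,
made monic in $y$, is the minimal polynomial of $x$ over the corresponding
field. By the usual proof of L\"uroth's theorem, any of its non-constant
coefficients generates that field. If $K(\psi)\subset K(\psi')$, the function
$\phi$ with $\psi=\phi\circ\psi'$ is found by solving a linear system.
Finally, the maximal chains are read off from the inclusions among the sets
$I$, and by Step II there are polynomially many. \qed

\vsp

\section{Decompositions over the rationals}
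\label{sec:Q}

Write $G_\Q=\gal(\Qb/\Q)$. We will use three arithmetic results.
\begin{itemize}
\item[(i)] (Mazur \cite{mazur}, Kenku \cite{kenku}) An elliptic curve over
$\Q$ has at most eight $G_\Q$-stable finite cyclic subgroups.
\item[(ii)] (Merel \cite{merel}) The number of $F$-rational torsion points on
an elliptic curve over a number field $F$ is bounded in terms of $[F:\Q]$.
\item[(iii)] (Faltings \cite{faltings}) A curve of genus at least $2$ over
$\Q$ has only finitely many rational points.
\end{itemize}
It follows from (i) that an elliptic curve over $\Q$ has at most eight
$G_\Q$-stable subgroups of any given finite order. Indeed, a stable subgroup
$T\simeq\Z/a\times\Z/ab$ is the preimage under multiplication by $a$ of the
stable cyclic group $aT$, and $a$ is determined by $|T|$ and $|aT|$.

\begin{prop}
\label{prop:Q}
Let $X\to Y$ be a cover of geometrically connected curves over $\Q$, with
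$g(X)\le1$. For each $m$, at most $c_3$ fields between $\Q(Y)$ and $\Q(X)$
have index $m$ in $\Q(X)$.
\end{prop}

\begin{proof}
These fields remain distinct after tensoring with $\Qb$. Apply Theorem
\ref{thm:structure} to the resulting curves, and discard the exceptions, of
which there are at most $c_0$. We may assume that some fields remain. Replace
$\Q(X)$ by their compositum and $\Q(Y)$ by their intersection. Both operations
commute with $\otimes_\Q\Qb$, so over $\Qb$ the new $X$ and $Y$ lie between
$X'$ and $Y'$. Hence the Galois closure $E$ of $X_\Qb\to Y_\Qb$ now has genus
at most $1$.

Write $X_\Qb=E/\Delta$ and $Y_\Qb=E/\Gamma$. The field $\Qb(E)$ is the
compositum of $\Qb$ with the Galois closure of $\Q(X)/\Q(Y)$, so it is Galois
over $\Q(Y)$. The group
$$
\G=\gal(\Qb(E)/\Q(X))
$$
maps onto $G_\Q$ with kernel $\Delta$; denote this map by
$\theta\mapsto\bar\theta$. If $\Q(W)$ is one of our fields, then
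$H=\gal(\Qb(E)/\Qb(W))$ is normal in $\gal(\Qb(E)/\Q(W))$, which contains
$\G$. For the same reason $\G$ normalizes $\Gamma$. So it suffices to bound
the number of groups $H$ of a given order which lie between $\Delta$ and
$\Gamma$ and are normalized by $\G$.

\vsp

\noindent
\framebox{{\bf Case:} $g(E)=0$}

There are at most $59$ such groups unless $\Gamma$ is dihedral of order
greater than $4$. In that case its cyclic subgroup $T$ of index $2$ is
characteristic, so $\G$ permutes the two fixed points of $T$. Let $\G_0$ be
the subgroup fixing both. Its image in $G_\Q$ is $\gal(\Qb/F)$ with
$[F:\Q]\le2$. The action on the tangent line at a fixed point identifies $T$
with a group of roots of unity, compatibly with the action of $\G_0$. By
raising to a power, we get the same description of every quotient of $T$.

At most one $H$ lies in $T$. All the others meet $T$ in the same subgroup
$T'$, and for them $H/T'$ is generated by an involution $\iota_H$, which is
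fixed by $\G$. Choose one of them, say $H_1$. Then $H$ is determined by
$\iota_H\iota_{H_1}\in T/T'$. This element is fixed by $\G_0$, so it
corresponds to a root of unity in $F$. There are at most six of these, and
hence at most seven groups $H$.

\vsp

\noindent
\framebox{{\bf Case:} $g(E)=1$}

We use the notation $E_0,\mu,T_H,\mu_H$ of subsection \ref{subsec:groups}. By
conjugation, $\G$ acts semilinearly on the elliptic curve $E_0$, preserving
each $T_H$. In particular $j(E_0)\in\Q$. Choose a model $\mathcal E$ of $E_0$
over $\Q$. Then $\theta\in\G$ acts on $\mathcal E(\Qb)$ by
$$
P\mapsto\varepsilon_\theta(\bar\theta P),
$$
where $\varepsilon:\G\to\mu$ is a continuous cocycle. On $\Delta$ it is the
natural map onto $\mu_\Delta$.

We claim that $\mathcal E$ can be chosen so that every $T_H$ is $G_\Q$-stable.
Suppose first that $\mu_\Delta\not\subset\{\pm1\}$. Then $\mu_\Delta$ and $-1$
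generate $\mu$. So $T_H$ is stable under $\mu$, and any model will do. Suppose
next that $\mu_\Delta\subset\{\pm1\}$. Then $\varepsilon$ induces a cocycle
$G_\Q\to\mu/\{\pm1\}$. As a Galois module, $\mu$ is the group of $w$-th roots
of unity, with $w\in\{2,4,6\}$. Kummer theory identifies the map
$H^1(G_\Q,\mu)\to H^1(G_\Q,\mu/\{\pm1\})$ with the surjection
$$
\Q^\times/(\Q^\times)^w\to\Q^\times/(\Q^\times)^{w/2}.
$$
Coboundaries also lift, so our cocycle lifts to a cocycle $G_\Q\to\mu$. After
twisting $\mathcal E$ by this lift we have $\varepsilon_\theta=\pm1$ for all
$\theta$, and the claim follows.

There are at most four possibilities for $\mu_H$. Each of them fixes the order
of $T_H$, and so by (i) leaves at most eight possibilities for $T_H$. Fix
$T=T_H$ and $\mu_H$, and choose a generator $\zeta$ of $\mu_H$. The elements
of $H$ above $\zeta$ form one coset $Ta_H$, and this coset determines $H$.

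Let $\G_1$ be the set of $\theta\in\G$ such that $\bar\theta$ acts trivially
on $\mu$ and $\varepsilon_\theta=1$. It is an open subgroup of index at most
$12$, so its image in $G_\Q$ is $\gal(\Qb/F)$ with $[F:\Q]\le12$. As $\G_1$
normalizes $H$ and fixes $\zeta$, it preserves $Ta_H$. Choose one group $H_1$
with the given invariants. Then the image of $a_Ha_{H_1}^{-1}$ in $E_0/T$ is
an $F$-rational torsion point of $\mathcal E/T$, and it determines $H$. By
(ii), the number of such points is bounded by an absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Q}]
Part (a) is Proposition \ref{prop:Q} for $f:\mathbf P^1\to\mathbf P^1$.

For Part (b), suppose that the $\phi_i$ have infinitely many common values on
$\Q$. Then the fiber product
$$
\phi_1(x_1)=\cdots=\phi_s(x_s)=t,
$$
which is finite over the $t$-line, has infinitely many rational points. So
does one of its irreducible components over $\Q$. This component is then
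geometrically irreducible, and by (iii) its normalization $X$ has genus at
most $1$. The subfields $\Q(x_i)$ of $\Q(X)$ all have the same degree over
$\Q(t)$. They are distinct, because $\Q(x_i)=\Q(x_j)$ would give
$x_i=\nu(x_j)$ with $\nu\in\Q(x)$ of degree one, and then
$\phi_j=\phi_i\circ\nu$. Proposition \ref{prop:Q} now shows that $s\le c_3$.
\end{proof}

\begin{remark}
By Theorem \ref{thm:Q}(a), a function of degree $n$ has at most $c_3\tau(n)$
decompositions over $\Q$, and $x^n$ has $\tau(n)$. The theorem does not extend
to all number fields. Over $\Q(i)$, let $\phi_\alpha$ be the map induced on
the $x$-line by the endomorphism $\alpha\in\Z[i]$ of $y^2=x^3-x$. Then
$\phi_d=\phi_{\bar\alpha}\circ\phi_\alpha$ whenever $\alpha\bar\alpha=d$. So
$\phi_d$ has a decomposition of type $(d,d)$ for each ideal of norm $d$, and
the number of these ideals is unbounded.
\end{remark}

\vsp

\end{document}
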